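\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Fractal Approximation and Bourgain's Constant]{Fractal Approximation for Harmonic Measure and Computability of Bourgain's Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For $n\ge3$ we study the supremum $d_n$ of the Hausdorff dimension of harmonic measure over all domains in $\R^n$. The number $n-d_n$ is Bourgain's constant. We replace a piece of an arbitrary Green function by a finite system of point charges, and we use the charges to construct a self-similar Cantor set whose harmonic measure has prescribed entropy and Lyapunov exponent up to a small error. This gives a formula for $d_n$ as the limit of finite dimensional extremal problems, together with a rate of convergence. It follows that self-similar sets generated by at most $N$ homotheties come within $O(\log\log N/\sqrt{\log N})$ of $d_n$, and that Bourgain's constant is a computable real number.
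\end{abstract}

\maketitle

\section{Introduction}

Harmonic measure describes where Brownian motion leaves a domain, and its dimension tells how large a part of the boundary is actually used (see the surveys \cite{BS,Bi}). A basic extremal problem is to find
\begin{equation}\label{dn}
d_n:=\sup_\Omega\,\dim_H\omega_\Omega ,
\end{equation}
where $\Omega$ runs over all domains in $\R^n$ whose harmonic measure $\omega_\Omega$ is not zero. The number $b_n=n-d_n$ is known as \emph{Bourgain's constant}.

In the plane the answer is known. Makarov \cite{Ma85} showed that the dimension is $1$ for simply connected domains, and Jones and Wolff \cite{JW} showed that it never exceeds $1$. Thus $d_2=1$.

For $n\ge3$ much less is understood. Bourgain \cite{Bo} proved that $d_n<n$. Wolff \cite{Wo} constructed snowflakes which show that $d_3>2$, and $d_n>n-1$ for all $n\ge 3$, see \cite{LVV}. Bishop \cite{Bi} conjectured the bound $d_n\le n-1/(n-1)$. The first explicit upper bounds are due to Badger and Genschaw \cite{BG}. Albert, Badger and Genschaw \cite{ABG} obtained $d_3<2.99999$, and the recent preprints \cite{gap,drop} give lower bounds on $b_n$ that do not depend on $n$. In the other direction, a numerical experiment \cite{GLFS} suggests that $d_3\ge2.005$. These are one-sided estimates, and to our knowledge none of the methods is known to converge to $d_n$.

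We also recall the principle of \emph{fractal approximation} in the plane, which was put forward by Carleson and Jones \cite{CJ} and established by Makarov \cite{Ma98}. It says that the universal multifractal spectrum of harmonic measure of simply connected domains can be found by looking only at conformal fractals; see also \cite{BMS,BS}. Its proof relies on conformal mappings.

This paper answers two questions about \eqref{dn}. The first is whether fractal approximation holds in space, and how complicated an almost extremal fractal has to be. We show that for every small $\varepsilon>0$ there is a self-similar Cantor set, generated by at most $\exp(C\varepsilon^{-2}\log^2(1/\varepsilon))$ homotheties, whose harmonic measure has dimension at least $d_n-\varepsilon$, see Theorem \ref{fractal}.

The second is whether $d_n$ can be determined by a finite procedure. We express $d_n$ as the limit of explicit extremal problems for finitely many point charges, with an error bound on both sides, see Theorem \ref{formula}. Hence $d_n$ can be computed to any given accuracy, see Theorem \ref{computable}. We do not find $d_n$ in closed form, and the procedure is far too slow to produce new digits.

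The proofs rest on two approximation results. Theorem \ref{cantor} turns a system of charges into a Cantor set and finds the dimension of its harmonic measure. Theorem \ref{local} turns an arbitrary non-negative subharmonic function, seen over a fixed number of scales in one cube, into such a system. The first plays the role of Katok's horseshoes \cite{Ka} and gives the lower bound on $d_n$. The second is applied in all cubes and gives the matching upper bound. Two difficulties have to be overcome. The values of a Green function differ by exponentially large factors from place to place, so errors must be controlled in the relative sense. Also, an arbitrary boundary may be almost invisible over long ranges of scales.

Several ingredients have earlier counterparts. Carleson \cite{Ca} studied the dimension of harmonic measure on planar Cantor sets by means of entropy. David, Jeznach and Julia \cite{DJJ} built Cantor sets by prescribing the potentials of point charges. The replacement of a Riesz measure by atoms is in the spirit of Yulmukhametov \cite{Yu}, and that of a potential by small balls is familiar from homogenization \cite{CM}. Summation of entropy over scales is used as in \cite{HS}. An approximation which controls both the capacity and the dimension of the equilibrium measure also appears in \cite{gap}. The main point here is that the size of the approximating object is bounded in terms of $n$ and the accuracy alone.

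Section \ref{prelim} collects the facts from potential theory that we need, and Section \ref{results} states the main results. The two approximation theorems are proved in Sections \ref{sec-cantor} and \ref{sec-local}. In Section \ref{proofs} we deduce the main results from them. Section \ref{application} comments on Wolff's examples.

\section{Notations and Preliminaries}\label{prelim}

We fix $n\ge3$. Unless we say otherwise, positive constants $C$, $c$, $L_0$ and the constants in $O(\cdot)$ depend only on $n$. They may change from line to line. The facts in Sections 2.2 and 2.3 can be found in \cite{AG,La}.

\subsection{Dimensions of measures}
For a finite Borel measure $\mu$ on $\R^n$, let $\dim_H\mu$ be the infimum of the Hausdorff dimensions of Borel sets of full measure, and let
\[
\underline d_\mu(x)=\liminf_{t\to0}\frac{\log\mu(B(x,t))}{\log t},\qquad
\overline d_\mu(x)=\limsup_{t\to0}\frac{\log\mu(B(x,t))}{\log t}.
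\]
Then $\dim_H\mu$ is the essential supremum of $\underline d_\mu$, see \cite[Chapter 10]{Fa}.

\subsection{Subharmonic functions}
Put $k(x)=|x|^{2-n}$ and $U^\nu=k*\nu$, and define $c_n$ by $\Delta k=-c_n\delta_0$. The \emph{Riesz measure} of a subharmonic function $u$ is $\mu=c_n^{-1}\Delta u$. Let $u\ge0$ be subharmonic near $\overline B(x,\rho)$, and let $m(x,\rho)$ be its mean over $\partial B(x,\rho)$. Jensen's formula reads
\begin{equation}\label{jensen}
m(x,\rho)=u(x)+(n-2)\int_0^\rho\mu(B(x,t))\,t^{1-n}\,dt .
\end{equation}
This formula and the Poisson formula give
\begin{equation}\label{means}
\mu(B(x,\rho/2))\le C\rho^{n-2}m(x,\rho),\qquad \sup_{B(x,\rho/2)}u\le C\,m(x,\rho).
\end{equation}
If $f$ is positive and harmonic on $B(x,\rho)$ and $|y-x|\le\rho/2$, then by Harnack's inequality $f(y)\ge cf(x)$ and $f(y)=f(x)(1+O(|y-x|/\rho))$.

\subsection{Harmonic measure and capacity}
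Let $\Omega$ be a domain and $o\in\Omega$. Denote by $\omega^o_\Omega$ the harmonic measure with pole $o$, restricted to the finite boundary. Its null sets do not depend on $o$, and it does not charge polar sets. The Green function
\begin{equation}\label{green}
k(\cdot-o)-U^{\omega^o_\Omega}
\end{equation}
is non-negative on $\R^n$ and subharmonic off $o$, with Riesz measure $\omega_\Omega^o$. It vanishes off $\overline\Omega$ and quasi-everywhere (q.e.) on $\partial\Omega$. If $\Omega$ is bounded, then $\omega^o_\Omega$ is a probability measure.

A compact set $F$ of positive capacity has an equilibrium probability measure $\omega_F$. It satisfies $U^{\omega_F}\le1/\capa F$, with equality q.e.\ on $F$. Measures with bounded potential do not charge polar sets, so for every such measure $\nu$ on $F$,
\begin{equation}\label{recip}
\int U^\nu\,d\omega_F=\frac{\nu(F)}{\capa F}.
\end{equation}
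If $\Omega=\R^n\setminus F$ is connected, then $\omega_F$ is equivalent to $\omega^o_\Omega$, and we call it the \emph{harmonic measure of $F$}. Capacity is continuous along decreasing sequences of compact sets.

\subsection{The heat kernel}
Let $g_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$. Then $k=c_n\int_0^\infty g_\tau\,d\tau$. By Poisson summation, for $t\ge h^2/2$ and all $y$,
\begin{equation}\label{poisson1}
\sum_{z\in h\Z^n}h^ng_t(z-y)=1+O(e^{-2t/h^2}).
\end{equation}
We have $g_t(z-y)g_\tau(x-z)=g_{t+\tau}(x-y)g_{\tau'}(z-z_0)$, where $\tau'=t\tau/(t+\tau)$ and $z_0$ does not depend on $z$. Hence, for $t,\tau\ge h^2$,
\begin{equation}\label{poisson2}
\sum_{z\in h\Z^n}h^ng_t(z-y)g_\tau(x-z)=g_{t+\tau}(x-y)\bigl(1+O(e^{-\min\{t,\tau\}/h^2})\bigr).
\end{equation}

\section{Main Results: fractal approximation and computability}\label{results}

\subsection{Configurations of charges}
Let $L\ge2$ be an integer and put $A=L^{3n}$. Consider distinct points $x_1,\dots,x_N\in\overline B(0,3)$ and numbers $p_i\ge2^{-L}$ with $\sum_ip_i=1$. Set
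\begin{equation}\label{defv}
v=1-\sum_jp_jk(\cdot-x_j),\qquad v_i=1-\sum_{j\ne i}p_jk(\cdot-x_j),\qquad \eta_i=v_i(x_i).
\end{equation}
We call $\mathcal C=\{(x_i,p_i)\}$ an \emph{$L$-configuration} if the following conditions hold:
\begin{enumerate}
\item[(C1)] $\eta_i>0$ for all $i$, so that $r_i:=(p_i/\eta_i)^{1/(n-2)}$ is defined;
\item[(C2)] $Ar_i\le1$, and the balls $\overline B(x_i,Ar_i)$ are pairwise disjoint;
\item[(C3)] $v\ge0$ on every sphere $\partial B(x_i,Ar_i)$.
\end{enumerate}
Informally, $v$ is close to the Green function, with pole at infinity, of the exterior of the balls $\overline B(x_i,r_i)$.

Note that $N\le2^L$. Since $p_i=\eta_ir_i^{n-2}\le 1/A$ and $|x_i-x_j|\le6$, we have
\begin{equation}\label{eta}
2^{-L}\le p_i\le\eta_i\le\overline\eta:=1-\tfrac12\,6^{2-n}.
\end{equation}
Define the \emph{entropy} and the \emph{Lyapunov exponent} of $\mathcal C$ by
\[
H(\mathcal C)=\sum_ip_i\log\frac1{p_i},\qquad \chi(\mathcal C)=\sum_ip_i\log\frac1{r_i}.
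\]
Then $\chi\ge\log A\ge1$ and $H-(n-2)\chi=\sum_ip_i\log(1/\eta_i)\ge0$. Comparing volumes in (C2) gives $\sum_ir_i^n\le1$, and so $H\le n\chi$. We shall see that $L$-configurations exist for all large $L$. Put
\[
\Theta_L=\sup_{\mathcal C}\frac{H(\mathcal C)}{\chi(\mathcal C)}\in[n-2,n],\qquad \theta_L=1-\frac{n-2}{\Theta_L},
\]
where the supremum is over all $L$-configurations. Thus every $L$-configuration satisfies
\begin{equation}\label{theta}
\sum_ip_i\log\frac1{\eta_i}\le\theta_L\sum_ip_i\log\frac1{p_i}.
\end{equation}

\subsection{A formula for Bourgain's constant}
\begin{theorem}\label{formula}
There are constants $C$ and $L_0$ such that for all $L\ge L_0$,
\[
\Theta_L-\frac CL\le d_n\le\Theta_L+\frac{C\log L}{\sqrt L}.
\]
In particular, $b_n=n-\lim_{L\to\infty}\Theta_L$.
\end{theorem}

\subsection{Fractal approximation}
By a \emph{self-similar Cantor set} we mean the attractor $E=\bigcup_iS_i(E)$ of finitely many contracting homotheties $S_i(x)=x_i+r_ix$ for which the sets $S_i(E)$ are disjoint.

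\begin{theorem}\label{fractal}
For every sufficiently large $N$ there is a self-similar Cantor set $E\subset\R^n$ of positive capacity, generated by at most $N$ homotheties, such that
\[
\underline d_{\omega_E}(x)\ge d_n-\frac{C\log\log N}{\sqrt{\log N}}\quad\text{for $\omega_E$-almost every }x.
\]
\end{theorem}

\subsection{Computability}
A real number is \emph{computable} if some algorithm, given a rational $\varepsilon>0$, returns a rational number within $\varepsilon$ of it.

\begin{theorem}\label{computable}
For every $n\ge3$, Bourgain's constant $b_n$ is computable.
\end{theorem}

\section{Harmonic measure on the Cantor set of a configuration}\label{sec-cantor}

Fix an $L$-configuration $\mathcal C$ and let $S_i(x)=x_i+r_ix$. By (C2), the maps $S_i$ send $\overline B(0,A)$ to disjoint subsets of $\overline B(0,4)$. So their attractor $E\subset\overline B(0,4)$ is a self-similar Cantor set with connected complement. For a word $I=i_1\dots i_j$ write $S_I=S_{i_1}\circ\dots\circ S_{i_j}$ and $r_I=r_{i_1}\cdots r_{i_j}$. Induction on $j$ gives
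\begin{equation}\label{isolated}
E\cap S_I(B(0,A))=S_I(E).
\end{equation}

\begin{theorem}\label{cantor}
If $L\ge L_0$, then $\capa E>0$, and for $\omega_E$-almost every $x$ both $\underline d_{\omega_E}(x)$ and $\overline d_{\omega_E}(x)$ are equal to $H(\mathcal C)/\chi(\mathcal C)+O(1/L)$.
\end{theorem}

The proof takes three steps.

\subsection{Estimating the capacity}
The function $v_i$ is harmonic near $\overline B(x_i,Ar_i)$. By (C3) it is positive on the boundary of this ball, and hence inside. Harnack's inequality yields
\begin{equation}\label{flat}
v_i(S_iy)=\eta_i\bigl(1+O(|y|/A)\bigr),\qquad |y|\le A/2.
\end{equation}

\begin{lemma}\label{capacity}
We have $\capa E=1+O(1/A)$.
\end{lemma}

\begin{proof}[Proof of the lemma]
Let $F\subset\overline B(0,4)$ be a compact set of positive capacity. Put $F'=\bigcup_iS_i(F)$ and $\sigma=\sum_ip_i(S_i)_*\omega_F$. On $S_i(F)$, the $i$-th summand of $\sigma$ has potential $p_ir_i^{2-n}/\capa F=\eta_i/\capa F$ q.e. At a point $x\in S_i(F)$, the $j$-th summand with $j\ne i$ has potential $p_jk(x-x_j)(1+O(1/A))$. Using \eqref{flat}, we get
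\[
U^\sigma=1-\eta_i+\frac{\eta_i}{\capa F}+O(1/A)\quad\text{q.e. on }S_i(F).
\]
Integrate this against $\omega_{F'}$. By \eqref{recip} and \eqref{eta},
\[
\Bigl|\frac1{\capa F'}-1\Bigr|\le\overline\eta\,\Bigl|\frac1{\capa F}-1\Bigr|+\frac CA.
\]
Now iterate, starting with $F=\overline B(0,4)$. The resulting sets decrease to $E$, and $\overline\eta<1$ depends only on $n$.
\end{proof}

\subsection{Estimating the measure of cylinders}
Write $\omega=\omega_E$. The numbers $\eta_i$ may be as small as $2^{-L}$, so an additive comparison of $v$ with the Green function of $E$ would not suffice. We use powers of $v$ as barriers instead.

\begin{lemma}\label{cylinders}
For every word $I$ and every $i$,
\[
\omega(S_{Ii}E)=p_i\bigl(1+O(1/L)\bigr)\,\omega(S_IE).
\]
\end{lemma}

\begin{proof}[Proof of the lemma]
Let $f_I=(1-\capa E\cdot U^\omega)\circ S_I$ on $B(0,A)$. This function is non-negative and subharmonic. By \eqref{isolated}, it is positive and harmonic off $E$ and vanishes q.e.\ on $E$. Its Riesz measure $\mu_I$ is carried by $E$, and
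\begin{equation}\label{mass}
\mu_I(E)=\capa E\cdot r_I^{2-n}\,\omega(S_IE).
\end{equation}
The function $f_I+U^{\mu_I}$ is positive and harmonic on $B(0,A)$. Let $\lambda_I$ be its value at $0$. By Harnack's inequality, $U^{\mu_I}=\lambda_I(1+O(1/A))$ q.e.\ on $E$. So \eqref{recip} and Lemma \ref{capacity} give
\begin{equation}\label{lambda}
\mu_I(E)=\lambda_I\bigl(1+O(1/A)\bigr).
\end{equation}

Put $T=L^3$, so that $A=T^n$. For $T\le|y|\le2T$ we have $U^{\mu_I}(y)=\mu_I(E)|y|^{2-n}(1+O(1/T))$. Using Harnack's inequality, \eqref{lambda} and \eqref{flat}, we obtain for such $y$ that
\begin{equation}\label{annulus}
\begin{aligned}
f_I(y)&=\lambda_I\bigl(1-|y|^{2-n}+O(T^{1-n})\bigr),\\
v(S_iy)&=\eta_i\bigl(1-|y|^{2-n}+O(T^{1-n})\bigr).
\end{aligned}
\end{equation}
The first formula also applies to $f_{Ii}=f_I\circ S_i$. Hence, if $|y|=T$, then both
\begin{equation}\label{increments}
\log\frac{f_I(S_i(2y))}{f_I(S_iy)}\quad\text{and}\quad\log\frac{v(S_i(2y))}{v(S_iy)}
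\quad\text{equal}\quad(1-2^{2-n})T^{2-n}\bigl(1+O(L^{-3})\bigr).
\end{equation}

Let $W=B(0,T)\setminus\bigcup_iS_i(\overline B(0,T))$. The functions $f_I$ and $v$ are harmonic near $\overline W$. By \eqref{annulus}, \eqref{eta} and the minimum principle in the exterior of the small balls, $2^{-L-1}\le v\le1$ on $\overline W$.

Take $\gamma=1-L^{-2}$ and let $t$ be the maximum of $f_I/v^\gamma$ on $\overline W$. The function $f_I-tv^\gamma$ is subharmonic and its maximum is $0$. Therefore the value $t$ is attained on $\partial W$. It cannot be attained at a point $S_iy$ with $|y|=T$, because by \eqref{increments} the ratio is strictly larger at $S_i(2y)\in W$. So it is attained on $\partial B(0,T)$, and $t=\lambda_I(1+O(1/T))$.

Next take $\gamma=1+L^{-2}$. Now $v^\gamma$ is subharmonic, and the ratio is strictly smaller at $S_i(2y)$ than at $S_iy$. The same argument shows that the minimum of $f_I/v^\gamma$ is $\lambda_I(1+O(1/T))$.

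In both cases $v^{\gamma-1}=1+O(1/L)$ on $\overline W$. Hence $f_I=\lambda_Iv\,(1+O(1/L))$ there. Evaluating on $S_i(\partial B(0,T))$, we find that $\lambda_{Ii}=\lambda_I\eta_i(1+O(1/L))$. Since $r_i^{n-2}\eta_i=p_i$, the lemma follows from \eqref{mass} and \eqref{lambda}.
\end{proof}

\subsection{Computing the pointwise dimension}
Let $i_1i_2\dots$ be the address of a point $x$ chosen according to $\omega$, and let $I_j=i_1\dots i_j$. By Lemma \ref{cylinders}, the conditional expectation of $\log(1/p_{i_{j+1}})$ given $I_j$ is $H(1+O(1/L))$, and that of $\log(1/r_{i_{j+1}})$ is $\chi(1+O(1/L))$. The same lemma gives
\[
-\frac1j\log\omega(S_{I_j}E)=\frac1j\sum_{l=1}^j\log\frac1{p_{i_l}}+O(1/L).
\]
Apply the strong law of large numbers for bounded martingale differences, and recall that $H\ge\chi\ge1$. Almost surely, every limit point of $\log\omega(S_{I_j}E)/\log r_{I_j}$ equals $(H/\chi)(1+O(1/L))$. Finally, \eqref{isolated} implies that
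\[
E\cap B(x,r_{I_j})\subset S_{I_j}E\subset B(x,9r_{I_j}),
\]
and the ratios $r_{I_{j+1}}/r_{I_j}$ are bounded away from zero. Since $H/\chi\le n$, Theorem \ref{cantor} follows.\qed

\section{Approximating subharmonic functions by configurations}\label{sec-local}

Put $R=4n$ and $q=\lfloor L/(40n)\rfloor$. Let $Q$ be a half-open cube with center $x_Q$ and side length $\ell_Q$, and set
\[
B_Q=\overline B(x_Q,2R\ell_Q),\qquad N_Q=\{x:\dist(x,\partial Q)\le L^{-2}\ell_Q\}.
\]
Given a subharmonic function $u\ge0$ near $B_Q$ with Riesz measure $\mu$, define
\[
M_Q=\sup_{B_Q}u,\qquad \Ent(Q)=\sum_{Q'}\mu(Q')\log\frac{\mu(Q)}{\mu(Q')}.
\]
Here and in the rest of this section, $Q'$ runs over the $2^{qn}$ cubes obtained from $Q$ by $q$ dyadic subdivisions.

\begin{theorem}\label{local}
Let $L\ge L_0$. Then $L$-configurations exist, and for all $u$ and $Q$ as above with $\mu(Q)>0$,
\[
\int_Q\log\frac{m(y,R\ell_Q)}{m(y,2^{-q}R\ell_Q)}\,d\mu(y)\le\theta_L\Ent(Q)+CM_Q\ell_Q^{n-2}\log L+CL\,\mu(N_Q).
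\]
\end{theorem}

We shall construct a configuration from $u$ and apply \eqref{theta} to it. The inequality is invariant under translations, dilations and multiplication of $u$ by constants. So we assume that $B_Q=\overline B(0,2)$ and $M_Q=1/4$. Put
\[
\rho_1=2^{-q},\qquad \rho_2=L^{-2}\ell_Q=(RL^2)^{-1}.
\]
It suffices to prove that
\begin{equation}\label{goal}
\int_Q\log\frac1{m(y,\rho_1)}\,d\mu(y)\le\theta_L\Ent(Q)+C\log L+CL\,\mu(N_Q).
\end{equation}
We take $L$ large, and we call a quantity \emph{negligible} if it is $O(4^{-L})$.

\subsection{Extending the function to the whole space}
Let $u_1=\max\{u,1-k\}$ on $B(0,2)$ and $u_1=1-k$ elsewhere. Since $u<1-k$ near $\partial B(0,2)$, the function $u_1$ is subharmonic on $\R^n$. It is non-negative and equals $u$ on $B(0,1)$. Its behavior at infinity shows that $u_1=1-U^\nu$, where $\nu$ is a probability measure on $\overline B(0,2)$. Moreover $\nu=\mu$ on $B(0,1)$, and in particular $\mu(Q)\le1$.

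Next we separate the mass in $Q$ from the rest. Let $G=\{x:0<\dist(x,\overline Q)<\rho_2\}$, and replace $\nu|_G$ by its balayage $\int_G\omega_G^y\,d\nu(y)$. By the properties of \eqref{green}, this preserves the mass, does not increase the potential, and does not change the potential off $\overline G$. We obtain a probability measure $\nu_1+\nu_2$ on $\overline B(0,2)$ with the following properties:
\begin{enumerate}
\item $\nu_1=\mu|_Q+\nu_0$, where $\nu_0\ge0$ is carried by $\partial Q$ and has mass at most $\mu(N_Q)$;
\item $\nu_2$ is carried by $\{x:\dist(x,\overline Q)\ge\rho_2\}$;
\item $w:=1-U^{\nu_1}-U^{\nu_2}$ satisfies $0\le w\le1$, and $w=u$ in the interior of $Q$.
\end{enumerate}

\subsection{Constructing point charges}
We discretize $\nu_1$ at a fine scale and $\nu_2$ at a coarse one. For $a=1,2$ let
\[
t_a=\rho_a^2/L^2,\qquad h_a=\rho_a/A^n,\qquad s_a=L^2h_a^2 .
\]
Since $L$ is large, we have
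\begin{equation}\label{params}
\rho_1\le\rho_2,\qquad h_1^{-n}\le2^{L/20},\qquad s_a\le t_a/L^3 .
\end{equation}
We regard the lattices $h_1\Z^n$ and $h_2\Z^n$ as disjoint index sets. For $z\in h_a\Z^n$ put
\[
\pi_a(y,z)=h_a^ng_{t_a}(z-y),\qquad p_z=\int\pi_a(y,z)\,d\nu_a(y).
\]
By \eqref{poisson1} and the identity $g_t(\xi)=2^{n/2}e^{-|\xi|^2/8t}g_{2t}(\xi)$, the quantities
\begin{equation}\label{coupling}
\sum_z\pi_a(y,z)-1\quad\text{and}\quad\sum_{|z-y|>\rho_a/4}\pi_a(y,z)\quad\text{are negligible,}
\end{equation}
uniformly in $y$.

Let $Z_a=\{z\in h_a\Z^n:p_z\ge2^{1-L}\}$ and $Z=Z_1\cup Z_2$. By \eqref{coupling}, every point of $Z_a$ lies within $\rho_a/4$ of the support of $\nu_a$. Hence $\dist(Z_1,Z_2)\ge\rho_2/2$. The ball $B(0,3)$ contains at most $Ch_1^{-n}$ lattice points, so \eqref{params} and \eqref{coupling} give
\begin{equation}\label{discard}
\sum_{z\notin Z}p_z\le2^{-4L/5}.
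\end{equation}
Define $v$, $v_z$ and $\eta_z$ by \eqref{defv} for the charges $(z,p_z)$, $z\in Z$.

To estimate these functions, put
\[
F_b=\nu_b*g_{t_b+s_b},\qquad D_b=c_n\int_0^{t_b+s_b}\nu_b*g_\tau\,d\tau\qquad(b=1,2).
\]
For $\tau\ge s_b$ the relative error in \eqref{poisson2} is $O(e^{-L^2})$. Since $U^{\nu_b}\le1$, it follows that for all $x$, up to a negligible error,
\begin{equation}\label{far}
1-\sum_{b=1}^2c_n\int_{s_b}^\infty\sum_{z'\in h_b\Z^n}p_{z'}g_\tau(x-z')\,d\tau=w(x)+D_1(x)+D_2(x).
\end{equation}
We also claim that, up to a negligible error,
\begin{equation}\label{FD}
L^{-2}t_bF_b(x')\le CD_b(x)\qquad\text{whenever }|x-x'|\le h_b.
\end{equation}
Indeed, drop the index $b$, and let $(1-L^{-2})t\le\tau\le t$ and $|\xi-\xi'|\le h$. If $|\xi|\le\rho=L\sqrt t$, then
\[
\frac{|\xi|^2}{4\tau}-\frac{|\xi'|^2}{4(t+s)}\le\frac{\rho^2(t+s-\tau)}{4\tau(t+s)}+\frac{\rho h}{2t}\le2,
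\]
and so $g_{t+s}(\xi')\le e^2g_\tau(\xi)$. If $|\xi|>\rho$, then $g_{t+s}(\xi')$ is negligible. Integrating with respect to $\nu_b$ and $\tau$ proves \eqref{FD}.

\begin{lemma}\label{lower}
If $z\in Z_a$ and $|x-z|<h_a/2$, then $v_z(x)\ge cL^{-2}t_ah_a^{-n}p_z$.
\end{lemma}

\begin{proof}[Proof of the lemma]
Write $k=c_n\int_0^\infty g_\tau\,d\tau$ in the definition of $v_z$. For the charges in $Z_b$, split the integral at $\tau=s_b$. The part $\tau\ge s_b$ is at most the corresponding sum over the whole lattice, which is given by \eqref{far}.

Consider the part $\tau<s_b$. Every $z'\in Z_b\setminus\{z\}$ satisfies $|x-z'|\ge h_b/2$. Hence $g_\tau(x-z')\le Cg_{h_b^2}(x-z')$ for $\tau\le h_b^2$. For $h_b^2\le\tau\le s_b$, formula \eqref{poisson2} gives
\[
\sum_{z'\in h_b\Z^n}p_{z'}g_\tau(x-z')\le C\,\nu_b*g_{t_b+\tau}(x)\le CF_b(x).
\]
So this part is at most $Cs_bF_b(x)$. By \eqref{params} and \eqref{FD}, that is at most $D_b(x)/2$ up to a negligible error.

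Since $w\ge0$, we conclude, again using \eqref{FD}, that up to negligible errors
\[
v_z(x)\ge\tfrac12D_a(x)\ge cL^{-2}t_aF_a(z)\ge c'L^{-2}t_ah_a^{-n}p_z .
\]
The errors can be absorbed, because $L^{-2}t_ah_a^{-n}\ge1$ and $p_z\ge2^{1-L}$.
\end{proof}

By Lemma \ref{lower}, $\eta_z>0$, and $r_z=(p_z/\eta_z)^{1/(n-2)}$ satisfies $(r_z/h_a)^{n-2}\le CL^4A^{-2n}$. Therefore
\begin{equation}\label{small}
Ar_z\le h_a/4,\qquad z\in Z_a,
\end{equation}
and the balls $\overline B(z,Ar_z)$ are disjoint. The function $v_z$ is positive and harmonic on $B(z,h_a/2)$. By Harnack's inequality, on $\partial B(z,Ar_z)$ we have
\[
v=v_z-A^{2-n}\eta_z\ge(c-A^{2-n})\eta_z>0.
\]

The total charge $P=\sum_{z\in Z}p_z$ is $1+O(2^{-4L/5})$. Divide the charges by $P$ and dilate $\R^n$ by the factor $P^{-1/(n-2)}$. This leaves the numbers $\eta_z$ unchanged and multiplies each $r_z$ by the same factor. So we obtain an $L$-configuration. In particular such configurations exist, and \eqref{theta} gives
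\begin{equation}\label{applied}
\sum_{z\in Z}p_z\log\frac1{\eta_z}\le\theta_L\sum_{z\in Z}p_z\log\frac1{p_z}+C.
\end{equation}

\subsection{Comparing the charges with the function}
It remains to estimate the two sides of \eqref{applied}.

\begin{lemma}\label{upper}
If $y\in Q\setminus N_Q$, $z\in Z_1$ and $|z-y|\le\rho_1/4$, then
\[
\eta_z\le C\bigl(m(y,\rho_1)+2^{-L/2}\bigr).
\]
\end{lemma}

\begin{proof}[Proof of the lemma]
In the integral representation of $\eta_z=v_z(z)$, keep only the parts $\tau\ge s_b$. This gives an upper bound for $\eta_z$. It differs from the left side of \eqref{far} at $x=z$ by the terms coming from $z$ itself and from the lattice points outside $Z$.

We have $\int_{s_b}^\infty g_\tau\,d\tau\le Ch_1^{2-n}$. So by \eqref{small} the first of these terms is at most $Cp_zh_1^{2-n}\le\eta_z/2$. By \eqref{params} and \eqref{discard}, the others add up to at most $2^{-L/2}$. Thus
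\[
\eta_z\le2\,(w+D_1+D_2)(z)+C2^{-L/2}.
\]
The term $D_2(z)$ is negligible, since $z$ is at distance at least $\rho_2/2$ from the support of $\nu_2$. Further,
\[
w*g_{t_1+s_1}=w+c_n\int_0^{t_1+s_1}(\nu_1+\nu_2)*g_\tau\,d\tau\ge w+D_1 .
\]
Since $0\le w\le1$, the left side at $z$ is at most $\sup_{B(y,\rho_1/2)}w$, up to a negligible error. The ball $B(y,\rho_1/2)$ lies in the interior of $Q$, where $w=u$. Now apply \eqref{means}.
\end{proof}

We first bound the left side of \eqref{applied} from below. Let
\[
\phi(y)=-\log\bigl(m(y,\rho_1)+2^{-L/2}\bigr),\qquad\text{so that}\quad0\le\phi\le L\ \text{ on }Q.
\]
All terms on the left of \eqref{applied} are non-negative. Write $p_z$ as an integral and keep only the pairs $(y,z)$ considered in Lemma \ref{upper}. By \eqref{coupling} and \eqref{discard},
\[
\sum_{z\in Z}p_z\log\frac1{\eta_z}\ge\int_{Q\setminus N_Q}\phi\,d\mu-C\ge\int_Q\phi\,d\mu-L\mu(N_Q)-C .
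\]
If $y\in Q'$, then $Q'\subset B(y,\rho_1/2)$, and $m(y,\rho_1)\ge c\mu(Q')$ by \eqref{means}. Hence
\[
\int_Q\Bigl(\log\frac1{m(y,\rho_1)}-\phi(y)\Bigr)d\mu(y)\le\int_Q\frac{2^{-L/2}}{m(y,\rho_1)}\,d\mu(y)\le C2^{qn-L/2}\le C .
\]
We have shown that
\begin{equation}\label{left}
\sum_{z\in Z}p_z\log\frac1{\eta_z}\ge\int_Q\log\frac1{m(y,\rho_1)}\,d\mu(y)-L\mu(N_Q)-C.
\end{equation}

To bound the right side of \eqref{applied}, put $\beta_z=h_2^n$ for $z\in Z_2$ and
\[
\beta_z=h_1^n+(h_1/\rho_1)^n\sum_{Q':\,\dist(z,Q')\le\rho_1}\mu(Q')\qquad\text{for }z\in Z_1 .
\]
Counting lattice points, we see that $\sum_{z\in Z}\beta_z\le C$. Since $\log x\le x$,
\[
\sum_{z\in Z}p_z\log\frac1{p_z}\le\sum_{z\in Z}p_z\log\frac1{\beta_z}+C .
\]
The points of $Z_2$ contribute at most $C\log L$ to the last sum. For $z\in Z_1$ we again write $p_z$ as an integral. If $y\in Q'$ and $|z-y|\le\rho_1/4$, then $\log(1/\beta_z)\le\log(1/\mu(Q'))+C\log L$. The remaining pairs are those with $|z-y|>\rho_1/4$ and those coming from $\nu_0$. Their total weight is at most $2\mu(N_Q)$ up to a negligible error, and for them $\log(1/\beta_z)\le L$. Finally,
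\[
\sum_{Q'}\mu(Q')\log\frac1{\mu(Q')}\le\Ent(Q)+1\le CL .
\]
Together with \eqref{coupling}, these estimates yield
\begin{equation}\label{right}
\sum_{z\in Z}p_z\log\frac1{p_z}\le\Ent(Q)+C\log L+2L\mu(N_Q).
\end{equation}
Since $0\le\theta_L\le1$, inequalities \eqref{applied}, \eqref{left} and \eqref{right} imply \eqref{goal}. This proves Theorem \ref{local}.\qed

\section{Proofs of Main Results}\label{proofs}

\subsection{Proof of Theorem \ref{formula}}
Theorem \ref{cantor} gives $d_n\ge H(\mathcal C)/\chi(\mathcal C)-C/L$ for every $L$-configuration $\mathcal C$. This is the lower bound. The Green function \eqref{green} vanishes $\omega_\Omega^o$-almost everywhere, so the upper bound is a special case of the following result.

\begin{proposition}\label{general}
Let $u\ge0$ be subharmonic on an open subset of $\R^n$, with Riesz measure $\mu$ of mass at most $1$. If $L\ge L_0$, then
\[
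\underline d_\mu(x)\le\Theta_L+\frac{C\log L}{\sqrt L}\quad\text{for $\mu$-almost every $x$ with }u(x)=0.
\]
\end{proposition}

Let $\alpha\in(\Theta_L,n]$ be such that $\{u=0,\ \underline d_\mu>\alpha\}$ has positive measure. We must show that $\alpha\le\Theta_L+C\log L/\sqrt L$. There are a Borel set $Y$ of positive measure and a number $t_0>0$ such that
\begin{equation}\label{frostman}
u(x)=0\quad\text{and}\quad\mu(B(x,t))\le t^\alpha\qquad\text{for }x\in Y,\ t\le t_0 .
\end{equation}

\subsubsection{Choosing the cubes}
Translate the dyadic grid by a vector $\xi\in[0,1)^n$. Let $\Gamma_j$ be the closed $L^{-2}2^{-j}$-neighborhood of the faces of the cubes of side $2^{-j}$, which we call cubes of generation $j$. Fix $x$. By Borel's normal number theorem, for Lebesgue almost every $\xi$ the set $\{j\ge0:x\in\Gamma_j\}$ has upper density at most $2nL^{-2}$. By Fubini's theorem we can fix $\xi$ so that this holds for $\mu$-almost every $x$. In particular, $\mu$ does not charge the faces of the cubes.

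Let $\varepsilon\in(0,1/2)$. By the martingale convergence theorem, there is a cube $Q_0$ of non-negative generation, with closure in the domain of $u$, such that
\[
\mu(Q_0)>0,\qquad\mu(Q_0\setminus Y)\le\varepsilon\mu(Q_0).
\]
Choose a neighborhood $X$ of $\overline{Q_0}$, relatively compact in the domain of $u$, with $\mu(X)\le2\mu(Q_0)$. Let $\mathcal D_j$ be the family of cubes of generation $j$ which lie in $Q_0$ and have positive measure. Put $Q^*=B(x_Q,7R\ell_Q)$. Choose $j_1$, not less than the generation of $Q_0$, so that $Q^*\subset X$ for all $Q\in\mathcal D_j$, $j\ge j_1$. For these $j$, bounded overlap gives
\begin{equation}\label{overlap}
\sum_{Q\in\mathcal D_j}\mu(Q^*)\le C\mu(Q_0).
\end{equation}
Also $\sum_{Q\in\mathcal D_j}\mu(N_Q)\le C\mu(X\cap\Gamma_j)$. So, by the choice of $\xi$ and Fatou's lemma,
\begin{equation}\label{collars}
\sum_{j=j_1}^{J}\sum_{Q\in\mathcal D_j}\mu(N_Q)\le CL^{-2}J\mu(Q_0)+o(J)\qquad\text{as }J\to\infty .
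\end{equation}
In the rest of this proof, the terms $o(J)$ and $O(1)$ may depend on everything except $J$.

Write $m_j(x)=m(x,R2^{-j})$. This sequence is non-increasing in $j$. Put $K=\sqrt L$, and call a cube $Q\in\mathcal D_j$ \emph{heavy} if $M_Q\ell_Q^{n-2}\le K\mu(Q)$, and \emph{light} otherwise. Theorem \ref{local} is useful only for heavy cubes. In light cubes the means decay slowly on average.

\begin{lemma}\label{light}
If $j\ge j_1$ and $Q\in\mathcal D_j$ is light, then
\[
\int_Q\log\frac{m_j}{m_{j+1}}\,d\mu\le\frac{C\log K}{K}\,\mu(Q^*).
\]
\end{lemma}

\begin{proof}[Proof of the lemma]
Write $\ell=\ell_Q$ and let $x\in Q$. We have $Q\subset B(x,R\ell/4)$, $B_Q\subset B(x,3R\ell)$ and $\overline B(x,6R\ell)\subset Q^*$. So \eqref{jensen} and \eqref{means} give
\begin{gather*}
m_j(x)-m_{j+1}(x)\le C\mu(Q^*)\ell^{2-n},\qquad m_{j+1}(x)\ge c\mu(Q)\ell^{2-n},\\
M_Q\le Cm(x,6R\ell)\le C_1\bigl(m_{j+1}(x)+\mu(Q^*)\ell^{2-n}\bigr).
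\end{gather*}
Suppose first that $M_Q\ell^{n-2}\ge2C_1\mu(Q^*)$. Then $m_{j+1}(x)\ge M_Q/(2C_1)\ge cK\mu(Q)\ell^{2-n}$, and the integrand is at most $C\mu(Q^*)/(K\mu(Q))$.

Otherwise $\mu(Q)<2C_1\mu(Q^*)/K$. The integral is at most $\mu(Q)\log(1+C\mu(Q^*)/\mu(Q))$. This expression increases with $\mu(Q)$, and the lemma follows.
\end{proof}

\subsubsection{Summing over scales}
Fix a large integer $J$. Start with the family $\mathcal D_{j_1}$. Whenever the family contains a cube $Q$ of generation $j<J$, replace $Q$ by its subcubes in $\mathcal D_{j+q}$ if it is heavy, and by its subcubes in $\mathcal D_{j+1}$ if it is light. The process ends with a partition of $Q_0$, up to a null set, into cubes of generations between $J$ and $J+q$.

Apply Theorem \ref{local} to every heavy cube that was replaced and Lemma \ref{light} to every light one, and add the inequalities. The left sides telescope to at least $\int_{Q_0}\log(m_{j_1}/m_J)\,d\mu$. Put
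\[
H_j=\sum_{Q\in\mathcal D_j}\mu(Q)\log\frac1{\mu(Q)}.
\]
Every replacement increases the entropy of the family or leaves it unchanged, and the increase at a heavy cube is $\Ent(Q)$. Hence the terms $\Ent(Q)$ add up to at most $H_{J+q}\le H_J+O(1)$.

There are three kinds of error terms. Each point lies in at most $J/q+1$ replaced heavy cubes, so the terms $CM_Q\ell_Q^{n-2}\log L$ add up to at most $CK(J/q+1)\mu(Q_0)\log L$. By \eqref{collars}, the terms $CL\mu(N_Q)$ add up to at most $CJ\mu(Q_0)/L+o(J)$. By \eqref{overlap}, the light cubes contribute at most $CJ\mu(Q_0)K^{-1}\log K$. Since $K=\sqrt L$ and $q\ge cL$, we arrive at
\begin{equation}\label{summed}
\int_{Q_0}\log\frac{m_{j_1}}{m_J}\,d\mu\le\theta_LH_J+\frac{C\log L}{\sqrt L}\,J\mu(Q_0)+o(J).
\end{equation}

\subsubsection{Passing to the dimension}
Let $\vartheta=1-(n-2)/\alpha$, so that $\vartheta>\theta_L$. Denote by $Q_J(x)$ the cube of generation $J$ which contains $x$, and put $b_J(x)=\mu(B(x,R2^{-J}))$. For $x\in Y$ and large $J$, Hedberg's argument \cite{He} applied to \eqref{jensen} and \eqref{frostman} gives
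\[
m_J(x)\le(n-2)\int_0^\infty\min\{t^\alpha,b_J(x)\}\,t^{1-n}\,dt=\frac{\alpha}{\alpha-n+2}\;b_J(x)^{\vartheta}.
\]
We have $b_J(x)\ge\mu(Q_J(x))$, and by \eqref{overlap},
\[
\int_{Q_0}\log\frac{b_J(x)}{\mu(Q_J(x))}\,d\mu(x)\le\sum_{Q\in\mathcal D_J}\mu(Q^*)=O(1).
\]
By \eqref{means}, the function $m_{j_1}$ is bounded away from zero almost everywhere on $Q_0$. The integrand in \eqref{summed} is non-negative, so we may discard $Q_0\setminus Y$ and obtain
\[
\int_{Q_0}\log\frac{m_{j_1}}{m_J}\,d\mu\ge\vartheta I_J-O(1),\qquad I_J:=\int_{Q_0\cap Y}\log\frac1{\mu(Q_J(x))}\,d\mu(x).
\]
The family $\mathcal D_J$ has at most $2^{nJ}$ members. Hence
\[
H_J-I_J\le\sum_{Q\in\mathcal D_J}\mu(Q\setminus Y)\log\frac1{\mu(Q\setminus Y)}\le\varepsilon nJ\mu(Q_0)+O(1).
\]
Moreover, \eqref{frostman} gives $I_J\ge(1-\varepsilon)\alpha J\mu(Q_0)\log2-O(1)$. Substitute these estimates into \eqref{summed}, divide by $J\mu(Q_0)$ and let $J\to\infty$. We get
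\[
(\vartheta-\theta_L)(1-\varepsilon)\,\alpha\log2\le\varepsilon n+\frac{C\log L}{\sqrt L}.
\]
Now let $\varepsilon\to0$. Since $(\vartheta-\theta_L)\alpha=(n-2)(\alpha-\Theta_L)/\Theta_L$ and $\Theta_L\le n$, it follows that $\alpha-\Theta_L\le C\log L/\sqrt L$. This proves Proposition \ref{general} and Theorem \ref{formula}.\qed

\subsection{Proof of Theorem \ref{fractal}}
Let $L=\lfloor\log_2N\rfloor$, and choose an $L$-configuration with $H/\chi\ge\Theta_L-1/L$. It has at most $2^L\le N$ charges. By Theorems \ref{cantor} and \ref{formula}, its Cantor set $E$ satisfies $\underline d_{\omega_E}\ge d_n-C\log L/\sqrt L$ almost everywhere.\qed

\subsection{Proof of Theorem \ref{computable}}
Fix integers $C$ and $L_0$ for which Theorem \ref{formula} holds. It is enough to give an algorithm which, given $L\ge L_0$ and a rational $\varepsilon\in(0,1/2)$, finds $\Theta_L$ within $C\varepsilon$.

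Fix $N\le2^L$, and introduce the radii $r_i$ and the relevant distances as additional variables. Then the statement that $\{(x_i,p_i)\}_{i\le N}$ is an $L$-configuration becomes a first order formula over the ordered field $\R$ with rational coefficients. In a configuration, all $p_i$ and $r_i$ lie in $[2^{-L},1]$. Using a Taylor expansion, compute a polynomial with rational coefficients which is within $\varepsilon$ of $\log(1/x)$ on this interval, and substitute it for $\log(1/x)$ in $H$ and $\chi$. Since $\chi\ge1$ and $H\le n\chi$, this changes $H/\chi$ by at most $2(n+1)\varepsilon$.

For rational $\beta$, the existence of a configuration with $N$ charges whose modified ratio exceeds $\beta$ is a first order sentence over $\R$ with rational coefficients. Such sentences are decidable by Tarski's theorem \cite{Ta}. Testing all $N\le2^L$ and all $\beta\in\varepsilon\Z\cap[-2n,3n]$ gives $\Theta_L$ with the required accuracy.\qed

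\begin{remark}
The constants $C$ and $L_0$ come from direct estimates, and no compactness argument enters their choice. We have not tried to evaluate them, and we do not claim that the rate in Theorem \ref{formula} is optimal.
\end{remark}

\section{Application: a comment on Wolff's examples}\label{application}

The domains of \cite{Wo,LVV} with $\dim_H\omega>n-1$ are bounded by snowflake surfaces. Recall that a compact set is \emph{Ahlfors regular} if it carries a measure which gives mass comparable to $t^s$, for some $s>0$, to all small balls of radius $t$ centered on the set. Self-similar Cantor sets have this property, see \cite{Hu}. Combining Theorem \ref{fractal} with the inequality $d_n>n-1$, we obtain the following.

\begin{corollary}
Let $n\ge3$. There is a self-similar Cantor set in $\R^n$ whose harmonic measure has lower pointwise dimension greater than $n-1$ almost everywhere. The supremum in \eqref{dn} does not change if it is taken only over domains whose boundary is totally disconnected and Ahlfors regular.
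\end{corollary}

Azzam \cite{Az} proved that on an Ahlfors regular boundary of dimension $s>n-1$, harmonic measure has dimension less than $s$. The corollary shows that regularity nevertheless gives no improvement of the universal bound $d_n$.

\begin{remark}
By Theorems \ref{cantor} and \ref{formula}, an inequality $d_n>\beta$ holds if and only if for some $L\ge L_0$ there is an $L$-configuration with $H/\chi>\beta+C/L$. Thus Wolff's theorem, and every other true strict lower bound on $d_n$, is witnessed by a single finite system of point charges.
\end{remark}

\end{document}
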